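# Online matching on the line: the optimal randomized ratio, and constant recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $O(\sqrt{\log n})$-competitive algorithm for online matching on the line. This matches the lower bound of Peserico and Scquizzato. We also give a deterministic $O(\log^{2/3}n)$-competitive algorithm. The best previous bound in both settings was $O(\log n)$. Finally, we give a deterministic $(1+\varepsilon)$-competitive algorithm whose amortized recourse depends only on $\varepsilon$. This proves a conjecture of Gupta, Krishnaswamy and Sandeep and answers a question of Megow and Nölke.

## 1. Introduction

A multiset $S$ of $N$ servers on the real line is given. Requests $r_1,\dots,r_n$, with $n\le N$, arrive one at a time. Each must be matched at once to a free server, at a cost equal to their distance. Let $\mathrm{OPT}_t$ be the offline optimum for the first $t$ requests, and let $\mathrm{OPT}=\mathrm{OPT}_n$. Randomized algorithms face an oblivious adversary. Logarithms are binary.

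In the model with *recourse*, earlier requests may be reassigned. The amortized recourse is at most $\alpha$ if, for every $t$, at most $\alpha t$ reassignments are made by time $t$.

### Previous results

Without recourse, the best ratio known was $O(\log n)$. Gupta and Lewi [5] achieved it with randomization, and Raghvendra [13] achieved it deterministically. Antoniadis, Fischer and Tönnis [1] proved an $\Omega(\log n)$ bound for broad classes of local, nearly symmetric algorithms. For arbitrary randomized algorithms, Peserico and Scquizzato [12] proved the lower bound $\sqrt{\log(n+1)}/15$ when $N=n=2^i-1$.

With recourse, Megow and Nölke [11] and Gupta, Krishnaswamy and Sandeep [6] obtained a constant ratio with amortized recourse $O(\log n)$. The former asked whether constant recourse suffices, and the latter conjectured that it does. Megow and Nölke also obtained ratio $1+\varepsilon$ with constant recourse on alternating instances. Harada [7] recently obtained ratio $3+\varepsilon$ with recourse $O(\varepsilon^{-3}\sqrt{\log n})$. He also reports a 2026 result, cited there as [DRS26], with ratio $1+\varepsilon$ and recourse $O(\varepsilon^{-4}\log n)$.

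### New results

**Theorem 1.** There is a randomized algorithm without recourse whose expected cost is at most $650\sqrt{\log n+4}\cdot\mathrm{OPT}$. Hence the randomized competitive ratio of online matching on the line is $\Theta(\sqrt{\log n})$.

**Theorem 2.** Given an upper bound $n\ge2$ on the number of requests, such as $N$, there is a deterministic $O(\log^{2/3}n)$-competitive algorithm without recourse.

**Theorem 3.** For every $\varepsilon\in(0,1]$, there is a deterministic algorithm with amortized recourse $O(\varepsilon^{-10})$ whose matching costs at most $(1+\varepsilon)\mathrm{OPT}_t$ at every time $t$.

**A conflicting claim.** The 2021 preprint [14] claims an $\Omega(\log n)$ lower bound for all algorithms. The proof of its Lemma 1 treats the coin flips that place a late request as independent of the set of free servers. That independence fails: the top-down update phase of the construction positions the early requests as a function of those same coin flips. Later work such as [7] lists $\Omega(\sqrt{\log n})$ as the general lower bound.

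### Approach

The algorithm of Theorem 1 is the classical Permutation algorithm [9, 10], run with tilted costs. Moving right costs $\theta$ per unit and moving left costs $1-\theta$, where $\theta$ is drawn at random once.

We decompose the flow into level sets, as in isotonic quantile regression. At each length scale, the expected cost is controlled by how far the antiderivative of a level set is from being affine. These deviations are the $\beta$-numbers of Dorronsoro [4] and Jones [8]. They are square-summable over scales, so Cauchy–Schwarz over $O(\log n)$ scales gives the square root.

Theorems 2 and 3 follow the same family of algorithms with a varying tilt. They rely on an inequality in the spirit of Bishop's upcrossing inequality [3]. Theorem 3 also uses binary-counter rebuilding [2, 6] and the idea of freezing cheap edges [11].

## 2. The tilted algorithm

The *flow* of a set of matched pairs $(r,s)$ is
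$$F(x)=\#\{\text{pairs with }r\le x\}-\#\{\text{pairs with }s\le x\}.$$
Its norm $\|F\|_1$ is the cost of rematching these requests to these servers optimally, that is, in sorted order. Put
$$G_t(x)=\#\{s\in S:s\le x\}-\#\{i\le t:r_i\le x\}.$$
If $F_t$ is an algorithm's flow after step $t$, then $H_t(x)=G_t(x)+F_t(x)$ counts its free servers in $(-\infty,x]$.

When $r_t$ arrives, let $k$ be the number of free servers $\le r_t$. Let $a$ be the largest of them, and let $b$ be the smallest free server $>r_t$. We call $(a,b)$ the *gap*. All our algorithms without recourse either *move left*, choosing $s_t=a$, or *move right*, choosing $s_t=b$. The *length* of the move is $\lambda_t=|s_t-r_t|$. A *tilt* is a number in $[1/4,3/4]$.

> **Algorithm $\mathrm{Tilt}_\theta$.** If only one of $a,b$ exists, take it. Otherwise move right if and only if
> $$|\{x\in(a,b):G_t(x)\ge k\}|\ge\theta(b-a).$$

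For Theorem 1 we draw a uniformly random tilt $\theta$ and run $\mathrm{Tilt}_\theta$.

Write $F^\theta_t$ and $H^\theta_t$ for the functions of this run. On a fixed input, the run is piecewise constant in $\theta$ with finitely many pieces. So all tilts can be simulated together. Define
$$\Phi_\theta(F)=\int\big(\theta F^++(1-\theta)F^-\big)\,dx .$$

**Lemma 4.** Let $z_1\le\dots\le z_{N-t}$ be the free servers of $\mathrm{Tilt}_\theta$ after step $t$.

(a) Each $z_k$ minimizes $z\mapsto\int_0^z(\mathbf 1[G_t\ge k]-\theta)$ over $\mathbb R$.

(b) $F_t^\theta(x)$ is nonincreasing in $\theta$.

(c) $\Phi_\theta(F^\theta_t)\le\max(\theta,1-\theta)\,\mathrm{OPT}_t$.

*Proof.* (a) At time $0$ the indicator is that of $[z_k,\infty)$, so the claim holds. For the induction step, let the $z_k$ be the free servers after step $t-1$. Let $i$ of them be $\le r_t$, and put
$$Q_k(z)=\int_{r_t}^z(\mathbf 1[G_{t-1}\ge k]-\theta),\qquad v_k=Q_k(z_k)=\min Q_k.$$
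We have $Q_k\le Q_{k+1}$ left of $r_t$, and $Q_k\ge Q_{k+1}$ right of $r_t$. The corresponding function $\tilde Q_k$ for $G_t$ equals $Q_k$ on the left and $Q_{k+1}$ on the right. Hence $\tilde Q_k=\min(Q_k,Q_{k+1})$, and it is minimized at $z_k$ or at $z_{k+1}$.

- If $k<i$, then $v_k\le Q_k(z_{k+1})\le v_{k+1}$, so $z_k$ is a minimizer.
- If $k>i$, then $v_{k+1}\le Q_{k+1}(z_k)\le v_k$, so $z_{k+1}$ is a minimizer.
- If $k=i$, the algorithm leaves $z_i$ free exactly when $\tilde Q_i(z_i)\le\tilde Q_i(z_{i+1})$. Otherwise it leaves $z_{i+1}$ free.

In each case the new $k$-th free server is a minimizer.

(b) Let $z,z'$ be minimizers for tilts $\theta<\theta'$. Adding their optimality inequalities gives $(\theta'-\theta)(z'-z)\ge0$. So the free servers move right as $\theta$ grows.

(c) For any matching of the first $t$ requests, with flow $F$ and $H=G_t+F$,
$$\Phi_\theta(F)=\sum_{k\in\mathbb Z}\int\big(\theta\,\mathbf 1[H\ge k>G_t]+(1-\theta)\,\mathbf 1[G_t\ge k>H]\big).$$
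For $1\le k\le N-t$, the $k$-th term is, up to a constant, the function in (a) evaluated at the $k$-th free server. The other terms do not depend on the matching. Thus $F_t^\theta$ minimizes $\Phi_\theta$ among these flows. Compare it with the flow of an optimal matching. ∎

## 3. Cells

A *cell* is a pair $c=(x,y)$, where $y\in\mathbb Z$ and $x\in\mathbb R$ is not a server or request position. We measure sets of cells by Lebesgue measure times counting measure.

The cell is *on* for a flow $F$ if $F(x)\ge y$, and *off* otherwise. "On at $(t,\theta)$" refers to $F_t^\theta$. The distance $\|F-F'\|_1$ is the measure of the cells whose states differ.

A move *flips* exactly one cell above each point $x$ that it crosses. Right moves switch cells on, and left moves switch them off. So an algorithm's cost is the total measure of its flips.

Let $G_*$ be minus the flow of an optimal matching of all $n$ requests. Then $\|G_*\|_1=\mathrm{OPT}$, and $G_n-G_*$ is nondecreasing. For a fixed cell $(x,y)$ define
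$$d_t(z)=\mathbf 1[G_t(z)-G_t(x)\ge y],\qquad t\in\{0,\dots,n,*\}.$$
Each of $G_1,\dots,G_n,G_*$ arises from its predecessor by subtracting a nondecreasing function. Therefore
$$d_0\le\dots\le d_n\le d_*\ \text{ left of }x,\qquad d_0\ge\dots\ge d_n\ge d_*\ \text{ right of }x.\tag{1}$$
Define, with values in $[0,\infty]$,
$$L_t(\theta)=\sup_{p\le x}\int_p^x(d_t-\theta),\qquad R_t(\theta)=\sup_{q\ge x}\int_x^q(\theta-d_t).$$
By (1), both are nondecreasing in $t$. As functions of $\theta$, $L_t$ is nonincreasing and $R_t$ is nondecreasing.

**Lemma 5.** If the cell is on at $(t,\theta)$, then $L_t(\theta)\ge R_t(\theta)$, and $\int_p^x(d_t-\theta)\ge0$ for some $p<x$. If it is off, then $R_t(\theta)\ge L_t(\theta)$, and $\int_x^q(\theta-d_t)\ge0$ for some $q>x$.

*Proof.* Put $k=G_t(x)+y$. Then $d_t=\mathbf 1[G_t\ge k]$, and the cell is on if and only if $H_t^\theta(x)\ge k$.

If $1\le k\le N-t$, being on means $z_k<x$, and both claims follow from Lemma 4(a). If $k\le0$, the cell is on and $d_t=1$ near $-\infty$, so $L_t=\infty$. If $k>N-t$, the cell is off and $d_t=0$ near $+\infty$, so $R_t=\infty$. ∎

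Suppose step $t$ of $\mathrm{Tilt}_\theta$ flips the cell. The *reach* of this flip is $|s_t-x|$. Its *height* is the oriented integral
$$h(t,\theta)=\int_x^{s_t}(\theta-d_t).$$
The key fact is that heights are ordered in time even across different tilts.

**Lemma 6.** Let $(t,\theta)$ and $(t',\theta')$ be flips of the same cell.

(a) Heights are nonnegative. If $t<t'$, then $h(t,\theta)\le h(t',\theta')$.

(b) Suppose $t\le t'$ and the two flips have the same direction. If $s_t$ is the server of the flip $(t,\theta)$, then
$$h(t',\theta')\ge h(t,\theta)+(\theta'-\theta)(s_t-x).$$

(c) Let $\Theta_t$ be the set of tilts for which step $t$ flips the cell with reach at least $\rho>0$ and height at most $\Lambda$. Then $\sum_t|\Theta_t|\le\Lambda/\rho$.

*Proof.* (a) Consider a right flip $(t,\theta)$, and put $k=G_{t-1}(x)+y$. Just before the flip there are $k-1$ free servers left of $x$, so $s_t$ is the $k$-th free server. Since $r_t<x$, we have $d_t=d_{t-1}$ right of $x$. Lemma 4(a) now gives
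$$h(t,\theta)=R_{t-1}(\theta)=R_t(\theta).$$
Symmetrically, a left flip has $h(t,\theta)=L_{t-1}(\theta)=L_t(\theta)$. In both cases, Lemma 5 gives
$$h(t,\theta)=\max\{L_{t-1}(\theta),R_{t-1}(\theta)\}=\min\{L_t(\theta),R_t(\theta)\}.$$
Let $t<t'$. If $\theta\le\theta'$, then $h(t,\theta)\le R_t(\theta)\le R_{t'-1}(\theta')\le h(t',\theta')$. If $\theta>\theta'$, use $L$ in place of $R$.

(b) For right flips, $h(t',\theta')=R_{t'}(\theta')\ge R_t(\theta')\ge\int_x^{s_t}(\theta'-d_t)$. Left flips are symmetric.

(c) All flips of the cell at step $t$ have the same direction, determined by whether $r_t<x$. By (b), the heights attained on $\Theta_t$ span an interval of length at least $\rho|\Theta_t|$. By (a), these subintervals of $[0,\Lambda]$ have disjoint interiors. ∎

### Bounds from the final instance

Assign the cell $(x,y)$ to *row* $k=G_*(x)+y$. Each row has one cell above each $x$. Put
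$$f_k=\mathbf 1[G_*\ge k]\ \text{ for }k\ge1,\qquad f_k=\mathbf 1[G_*<k]\ \text{ for }k\le0.$$
A cell of row $k$ has $d_*=f_k$ if $k\ge1$, and $d_*=1-f_k$ otherwise. Moreover,
$$\sum_k\|f_k\|_2^2=\sum_k\|f_k\|_1=\mathrm{OPT}.\tag{2}$$

Let $A$ be the set of *active* cells: those whose state is not the same for all times $0\le t\le n$ and all tilts.

**Lemma 7.** $|A|\le4\,\mathrm{OPT}$. In particular, every move of $\mathrm{Tilt}_\theta$ has length at most $4\,\mathrm{OPT}$.

*Proof.* Take an active cell in row $k$. By Lemma 5 and (1), $d_*$ has average at least $1/4$ on some $[p,x]$. It also has average at most $3/4$ on some $[x,q]$. So a one-sided maximal function of $f_k$ is at least $1/4$ at $x$: the left one if $k\ge1$, and the right one if $k\le0$.

F. Riesz's maximal inequality states that a one-sided maximal function of $f$ exceeds $\alpha$ on a set of measure at most $\|f\|_1/\alpha$. Let $\alpha\uparrow1/4$ and sum over rows using (2). ∎

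For a cell, let $P$ be an antiderivative of $d_*$. For $j\in\mathbb Z$ put
$$\beta_j=2^{-j}\min_{g\text{ affine}}\ \max_{|z-x|\le2^j}|P(z)-g(z)|.$$
The next estimate is classical [4, 8]. We include a proof.

**Lemma 8.** $\int\sum_j\beta_j(c)^2\,dc\le96\,\mathrm{OPT}$.

*Proof.* Fix a row and let $f=f_k$. We may take $P'=f$, since replacing $d_*$ by $1-d_*$ does not change $\beta_j$.

Take any translate of the dyadic grid, and let $c_J$ be the orthonormal Haar coefficients of $f$. For a grid interval $I$, let $\Delta(I)$ be the largest deviation of $P$ from its chord over $I$. Let $e_i(I)^2$ be the sum of $c_J^2$ over the grid intervals $J\subseteq I$ of length $2^{-i}|I|$.

The antiderivative of the Haar function of $J$ is a tent of height $|J|^{1/2}/2$ supported on $J$. Hence
$$\Delta(I)\le\tfrac12|I|^{1/2}\sum_{i\ge0}2^{-i/2}e_i(I).$$
Put $\sigma=\sum_{i\ge0}2^{-i/2}$. Cauchy–Schwarz and Bessel's inequality give
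$$\sum_I\frac{\Delta(I)^2}{|I|}\le\frac\sigma4\sum_i2^{-i/2}\sum_Ie_i(I)^2\le\frac{\sigma^2}4\|f\|_2^2\le3\|f\|_2^2 .$$

Now shift the grid uniformly in $[0,2^{j_0+2})$. For $j\le j_0$, let $I$ be the grid interval of length $2^{j+2}$ containing $x$. With probability $1/2$ it contains $[x-2^j,x+2^j]$, and then $\beta_j\le4\Delta(I)/|I|$. Thus $\beta_j^2\le32\,\mathbb E[\Delta(I)^2/|I|^2]$. Integrate over $x$, sum over $j\le j_0$, let $j_0\to\infty$, and use (2). ∎

For $p<x<q$ and a function $d$, define
$$T_{p,q}(d)=\frac{(q-x)\int_p^xd-(x-p)\int_x^qd}{q-p}.$$
This is the amount by which an antiderivative of $d$ exceeds, at $x$, its chord over $[p,q]$. It does not change if a constant is added to $d$. By (1) and the definition of $\beta_j$,
$$T_{p,q}(d_t)\le T_{p,q}(d_*)\le2^{j+1}\beta_j\qquad\text{whenever }[p,q]\subseteq[x-2^j,x+2^j].\tag{3}$$

## 4. Proof of Theorem 1

If $\mathrm{OPT}=0$, the cost is zero by Lemma 7. So assume $\mathrm{OPT}>0$.

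**Marginal costs.** Let $\mu_t=\Phi_\theta(F_t^\theta)-\Phi_\theta(F_{t-1}^\theta)$. Suppose step $t$ flips the cell $(x,y)$.

The function $H_t^\theta$ is constant between $r_t$ and $s_t$. So the cell flipped above another point $z$ of the move is $(z,y')$, where $y'=y+G_t(x)-G_t(z)$. Switching it on changes the integrand of $\Phi_\theta$ by $\theta-\mathbf 1[y'\le0]=\theta-d_t(z)$. Switching it off has the opposite effect. Hence, as an oriented integral,
$$\mu_t=\int_{r_t}^{s_t}(\theta-d_t).$$
On this interval $d_t=d_{t-1}$. As in the proof of Lemma 6, $s_t$ minimizes the antiderivative of $d_{t-1}-\theta$. So $\mu_t\ge0$. By Lemma 4(c), $\sum_t\mu_t\le\frac34\mathrm{OPT}$.

Let $p<q$ be the endpoints of the move, and write $h=h(t,\theta)$. For a right move, $\int_p^x(d_t-\theta)=h-\mu_t$ and $\int_x^q(d_t-\theta)=-h$. For a left move, these integrals are $h$ and $\mu_t-h$. In both cases
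$$T_{p,q}(d_t)=h-\mu_t\,|s_t-x|/\lambda_t.$$
Call $j=\lceil\log\lambda_t\rceil$ the *scale* of the move. By (3),
$$h(t,\theta)\le\mu_t+2^{j+1}\beta_j.\tag{4}$$

**Summing the moves.** Moves of length at most $\mathrm{OPT}/n$ cost at most $\mathrm{OPT}$ in total. By Lemma 7, the scales of all other moves lie in a fixed set of $J\le\log n+4$ integers. Put $\eta=1/(8\sqrt J)$.

Moves with $\mu_t>\eta\lambda_t$ have total length at most $3\,\mathrm{OPT}/(4\eta)=6\sqrt J\,\mathrm{OPT}$.

Consider a remaining move of scale $j$, and its flips in the half nearer to $r_t$. They have reach at least $2^{j-2}$. By (4), they have height at most $2^j(\eta+2\beta_j)$. The density of $\theta$ is $2$. So by Lemma 6(c), a given cell undergoes at most $8(\eta+2\beta_j)$ such flips in expectation.

Only active cells flip, and these flips make up half of each move. By Cauchy–Schwarz and Lemmas 7 and 8, the remaining moves have expected total length at most
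$$16\sum_j\int_A(\eta+2\beta_j)\le16\eta J|A|+32\sqrt{J|A|\cdot96\,\mathrm{OPT}}\le636\sqrt J\,\mathrm{OPT}.$$
The total is at most $(1+642\sqrt J)\,\mathrm{OPT}$. The matching lower bound is [12]. ∎

## 5. A jump inequality

A cell makes a *$\delta$-jump* over $[t,t']$, where $t<t'$, if for some tilts $\tau,\tau'$ one of the following holds:

- it is off at $(t,\tau)$ and on at $(t',\tau')$, with $\tau'\ge\tau+\delta$;
- it is on at $(t,\tau)$ and off at $(t',\tau')$, with $\tau'\le\tau-\delta$.

Let $\mathcal N_\delta(c)$ be the largest number of $\delta$-jumps of $c$ over time intervals with disjoint interiors.

**Lemma 9.** For $0<\delta\le1/2$, we have $\int\mathcal N_\delta(c)\,dc=O(\mathrm{OPT}/\delta^2)$.

*Proof.* Put $\eta=\delta/2$, and consider the grid of tilts $1/4+i\eta$. A *band* is the interval between two adjacent grid tilts. There are at most $1/(2\eta)$ bands.

**Crossings.** Fix an active cell, and list its flips at grid tilts in order of time. Within one step, order right flips by increasing tilt and left flips by decreasing tilt. By Lemma 6(a) and (b), heights are nondecreasing along the list.

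By Lemma 4(b), the grid tilts at which the cell is on form an initial segment of the grid. Each listed flip lengthens or shortens this segment by one. A *crossing* is a pair of consecutive listed flips with the same direction. It traverses one band, upward for right flips and downward for left flips. The crossings of a given band alternate in direction.

A $\delta$-jump over $[t,t']$ forces a crossing within steps $t+1,\dots,t'$. So it suffices to count crossings.

Give each crossing the reach $\rho$ and the height of its first flip. Its *scale* is $\lceil\log\rho\rceil$. By Lemma 6(b), its second flip is higher than its first by at least $\eta\rho$.

Number the crossings of one band $[\theta,\theta+\eta]$ in order, with reaches $\rho_i$, heights $h_i$ and scales $j_i$. By (1), upward and downward crossings satisfy, respectively,
$$\int_x^{x+\rho_i}(\theta-d_*)\ge h_i\ge0,\qquad\int_{x-\rho_i}^x(d_*-\theta-\eta)\ge h_i\ge0.\tag{5}$$
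Both $\rho_i$ and $\rho_{i+2}$ are distances from $x$ to the nearest free server on the same side in the same run. Hence $j_i\le j_{i+2}$.

Call crossing $i$ *receding* if $j_{i+1}\le j_i$, and *advancing* if $j_i<j_{i+1}<j_{i+2}$. Apart from the last two of its band, every crossing is advancing, receding, or followed in its band by a receding one. The exceptions contribute $O(|A|/\eta)$ to the integral.

**Receding crossings.** Suppose there are $\nu_j>0$ receding crossings of scale $j$, counted over all bands. Let the last of them in the list have number $i$ in its band. Each of them raises the height by at least $\eta2^{j-1}$, so $h_{i+1}\ge\nu_j\eta2^{j-1}$.

We have $\rho_i,\rho_{i+1}\le2^j<2\rho_i$. Apply (3) to the union of the two intervals that (5) gives for $i$ and $i+1$:
$$2^{j+1}\beta_j\ge\frac{\rho_i\,h_{i+1}}{\rho_i+\rho_{i+1}}\ge\frac{h_{i+1}}3.$$
So $\nu_j\le12\beta_j/\eta$. As $\nu_j$ is an integer, $\nu_j\le\nu_j^2\le144\beta_j^2/\eta^2$. By Lemma 8, receding crossings contribute $O(\mathrm{OPT}/\eta^2)$.

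**Advancing crossings.** If $i$ is advancing, all later crossings of its band have scale at least $j_{i+1}$. So the intervals $[j_i,j_{i+1}]$ of the advancing crossings of a band have disjoint interiors.

Let $M_j$ be the average of $d_*$ over the standard dyadic interval of length $2^j$ containing $x$. The slope of the best affine approximation in the definition of $\beta_j$ is within $2\beta_j$ of $M_j$. It is within $4\beta_j$ of the average of $d_*$ over any interval of scale $j$ in (5). Therefore:

- an upward crossing of scale $j$ has $M_j-6\beta_j\le\theta$;
- a downward crossing of scale $j$ has $M_j+6\beta_j\ge\theta+\eta$.

Say that $j$ *touches* a band if $[M_j-6\beta_j,M_j+6\beta_j]$ overlaps the band in length at least $\eta/3$. The number of bands touched by $j$ is an integer at most $36\beta_j/\eta$, so it is at most $(36\beta_j/\eta)^2$. Within a band, $j$ is an endpoint of at most two of the intervals $[j_i,j_{i+1}]$. By Lemma 8, the advancing crossings for which $j_i$ or $j_{i+1}$ touches the band contribute $O(\mathrm{OPT}/\eta^2)$.

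For every other advancing crossing, the sequence $(M_j)$ traverses the middle third of the band between indices $j_i$ and $j_{i+1}$. On row $k$, either $M_j$ or $1-M_j$ is the dyadic martingale of $f_k\ge0$, indexed by decreasing $j$. By Doob's upcrossing inequality, its number of upcrossings of an interval $[\alpha,\alpha+\eta/3]$ with $\alpha\ge0$ has integral at most $3\|f_k\|_1/\eta$.

The number of traversals is at most one plus twice the number of upcrossings. Integrating over $A$ and using (2) gives $O(\mathrm{OPT}/\eta)$ per band. This is $O(\mathrm{OPT}/\eta^2)$ over all bands. ∎

## 6. Proof of Theorem 2

A *guided algorithm* simulates all tilts and chooses a tilt $\tau_t$ at each step. Let $k$ be the number of its own free servers $\le r_t$. It moves right if and only if $H_t^{\tau_t}(r_t)\ge k$. The required server exists, because $0\le H_t^{\tau_t}\le N-t$.

**Lemma 10.** Every cell flipped by a guided algorithm at step $t$ ends in the state it has at $(t,\tau_t)$. Consequently only active cells flip, and every move has length at most $|A|$.

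*Proof.* After a right move, each crossed point $x$ has $H_t(x)=k\le H_t^{\tau_t}(x)$. The flipped cell is $(x,F_t(x))$, so it is on at $(t,\tau_t)$.

After a left move, $H_t(x)=k-1\ge H_t^{\tau_t}(x)$. The flipped cell is $(x,F_t(x)+1)$, so it is off at $(t,\tau_t)$.

All runs start with the zero flow, so the first flip of a cell shows that it is active. ∎

**The algorithm.** Put $m=\max(3,\lceil\log^{1/3}n\rceil)$, $B=2^m$ and $\eta=1/(4m)$. If both $a$ and $b$ exist, the *class* of the step is $\kappa=\lfloor\log_B(b-a)\rfloor$. With $u=B^{\kappa-1}$, choose
$$\tau_t=\frac14+\eta\log^+\frac{b-r_t}{u},$$
where $\log^+=\max(\log,0)$. This is a tilt, because $b-r_t<B^2u$. If $a$ or $b$ is missing, the move is forced. We then use any tilt and let the class be $\infty$.

**Analysis.** By Lemma 10 we may assume $\mathrm{OPT}>0$. Let $U$ and $V$ be the total lengths of right and left moves. The flips of a cell alternate in direction, so $V\le U+|A|$.

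Consider the right flips in the half of their move nearer to $b$. They have total measure $U/2$. Those that are the first flip of their cell have measure at most $|A|$.

Any other such flip, at time $t$ above $x$, has a preceding left flip of the same cell. Let that flip have time $t'$, request $r'$ and gap $(a',b')$. Then $a'<x<r'<b'\le b$. We distinguish four cases.

1. *The preceding move has length at most $\mathrm{OPT}/n$.* These flips have measure at most $\mathrm{OPT}$.

2. *Case 1 fails, and the two classes differ.* Then
$$\mathrm{OPT}/n<b'-a'\le(x-a')+(b-x)\le8\,\mathrm{OPT}.$$
So the earlier class takes one of at most $\log_B(8n)+2$ values. The gap around $x$ only grows, so each value arises in this way at most once per cell. The measure is $O(1+(\log n)/m)\,\mathrm{OPT}$.

3. *The classes agree, and $b-r_t<2u$.* Then $b-x<u$. So $x$ is within $u$ of $r'$, while the preceding move has length $r'-a'\ge(B-1)u$. The measure is at most $V/(B-1)\le V/7$.

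4. *The classes agree, and $b-r_t\ge2u$.* Since $b'-r'\le b-x\le(b-r_t)/2$, we have $\tau_t\ge\tau_{t'}+\eta$. By Lemma 10, the cell makes an $\eta$-jump over $[t',t]$. By Lemma 9, the measure is $O(m^2)\,\mathrm{OPT}$.

Altogether,
$$U/2\le U/7+O\big(m^2+(\log n)/m\big)\,\mathrm{OPT}.$$
Hence $U+V=O(\log^{2/3}n)\,\mathrm{OPT}$. ∎

## 7. Proof of Theorem 3

We first assume that bounds on the input are known.

**Proposition 11.** Suppose we are given $D>0$ and $n$, and are promised that $\mathrm{OPT}\le D$ and that at most $n$ requests arrive. Then a deterministic algorithm maintains a matching of cost $O(D)$ with $O(n)$ reassignments in total.

We construct a guided *base algorithm* whose flow changes slowly, and then rematch its pairs in groups.

### 7.1 The base algorithm

Let $K=\lfloor\log(4n)\rfloor+1$. The *rank* of step $t$ is the largest $\ell\ge1$ such that every free server of the base algorithm is at distance at least $2^\ell D/n$ from $r_t$. If there is no such $\ell$, the rank is $0$. Moves have length at most $4D$, so all ranks are below $K$.

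For a set $\mathcal T$ of times and a set $W$ of tilts, let $A(\mathcal T,W)$ be the set of cells whose state is not constant on $\mathcal T\times W$.

We maintain closed *windows* $W_0\supset W_1\supset\dots\supset W_K$ of lengths $w_\ell=12^{-\ell}/2$. The window $W_\ell$ is fixed during a level-$\ell$ *epoch*. Level $0$ has a single epoch, with $W_0=[1/4,3/4]$. If the current level-$\ell$ epoch began at step $s$, we maintain
$$|A([s,t],W_\ell)|\le4D\,2^{-\ell}.\tag{6}$$
For $\ell=0$ this is Lemma 7.

On the arrival of $r_t$, update the simulations and process $\ell=1,\dots,K$ in order. Start a new level-$\ell$ epoch if $t=1$, if a level-$(\ell-1)$ epoch has just started, or if (6) would fail.

To start the epoch, split $W_{\ell-1}$ into four equal closed intervals $Y$. By Lemma 4(b), the four sets $A(\{t\},Y)$ are disjoint. By (6) at level $\ell-1$, one of them has measure at most $2D\,2^{-\ell}$. Let $W_\ell$ be the middle third of that $Y$. Then (6) holds. Moreover, $W_\ell$ is at distance at least $w_\ell$ from both ends of $Y$, and hence from both ends of $W_{\ell-1}$.

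Finally, suppose step $t$ has rank $\ell$. Fix a nearest free server among $a,b$. Let $\tau_t=\min W_\ell$ if it is $b$, and $\tau_t=\max W_\ell$ if it is $a$. The resulting move is *near* if it goes to that server, and *far* otherwise.

A flip at step $t$ is *$\ell$-stray* if its cell is not in the set $A([s,t],W_\ell)$ of (6).

**Lemma 12.** For $1\le\ell\le K$:

(a) there are $O(288^\ell)$ level-$\ell$ epochs;

(b) the moves of rank below $\ell$ have total length $O(288^\ell D)$;

(c) the $\ell$-stray flips have total measure $O(288^\ell D)$;

(d) at most $16n\,2^{-\ell}$ steps have rank at least $\ell$.

*Proof.* (a) Suppose an epoch begun at $s$ ends because (6) would fail at $t$. Then $A([s,t],W_\ell)\setminus A(\{s\},Y)$ has measure more than $2D\,2^{-\ell}$. Each of its cells has one state throughout $\{s\}\times Y$, and later has the opposite state at a tilt in $W_\ell$. So it makes a $w_\ell$-jump within $[s,t]$.

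By Lemma 9, this happens $O(2^\ell/w_\ell^2)=O(288^\ell)$ times. Epochs started by lower levels add a geometric sum.

(b) Call a flip *small* if it belongs to a near move of rank below $\ell$. Small flips have total measure at most $2^\ell D$. We claim:

> (∗) Every flip at step $t$ that is not small leaves its cell in a state that the cell has at $(t,\theta)$ for some $\theta\in W_\ell$.

For ranks at least $\ell$, this holds by Lemma 10, because $\tau_t\in W_\ell$. A far right move of smaller rank has $\tau_t\ge\max W_\ell+w_\ell$. A far left move of smaller rank has $\tau_t\le\min W_\ell-w_\ell$. For these, (∗) follows from Lemmas 10 and 4(b).

Now consider a flip of a far move of rank below $\ell$. There are three possibilities.

- It is the first flip of its cell in the level-$\ell$ epoch. By (a), these flips have measure $O(288^\ell D)$.
- The preceding flip of its cell is small. These flips have measure at most $2^\ell D$.
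- Otherwise, (∗) for the preceding flip and the bound on $\tau_t$ give a $w_\ell$-jump between the two flips. By Lemma 9, these flips have measure $O(144^\ell D)$.

(c) Consider a stray flip that is not the first of its cell in the epoch. It and the preceding flip produce opposite states. By (∗), one of the two must be small. So the total measure is at most $O(288^\ell)|A|+2\cdot2^\ell D$.

(d) Put $\rho=2^\ell D/n$, and partition the line into intervals $I$ of length $\rho/2$. Suppose $I$ contains $n_I>0$ requests of rank at least $\ell$. From the arrival of the first of them onward, no free server lies at distance less than $\rho/2$ from $I$.

For $0<v<\rho/2$, put $x^-=\inf I-v$ and $x^+=\sup I+v$. From that arrival onward, $F(x^+)-F(x^-)$ increases by at least $n_I$. So at least $n_I$ active cells lie above $x^-$ and $x^+$ together. Integrating over $v$ and summing over $I$ gives $(\rho/2)\sum_In_I\le2|A|\le8D$. ∎

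### 7.2 Rematching: proof of Proposition 11

Let $\chi_\ell(t)$ be the sum of three terms:

- $1$, if step $t$ starts a level-$\ell$ epoch;
- $\lambda_t/D$, if step $t$ has rank below $\ell$;
- the measure of the $\ell$-stray flips of step $t$, divided by $D$.

Define the *clock*
$$C_t=\sum_{i\le t}\ \sum_{\ell=1}^K2^{-9\ell}\chi_\ell(i).$$
It can be computed online. Since $288<2^9$, Lemma 12 gives $C_t=O(1)$.

**Groups.** At time $t$, partition $[0,C_t)$ into maximal half-open dyadic intervals. They follow the binary expansion of $C_t$. So their lengths are distinct, and the part of $[0,C_t)$ after an interval $I$ is shorter than $I$.

The *group* of $I$ consists of the steps $i\le t$ with $C_{i-1}\in I$. These steps are consecutive, and together they advance the clock by less than $2|I|$. Let $\ell(I)$ be the largest $\ell\in\{1,\dots,K\}$ with $2|I|\le2^{-10\ell}$, or $0$ if there is none.

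**The output matching.** In the group of $I$, requests of rank below $\ell(I)$ keep their base servers. The other requests of the group are rematched optimally among their own base servers. A step in no group keeps its base server. Such a step has $\chi_K=0$, so its length is zero.

**Cost.** Let $\ell=\ell(I)\ge1$. The sum of $\chi_\ell$ over the group is less than $2^{-\ell}$. So the group lies within one level-$\ell$ epoch.

Let $X$ be the total length of its moves of rank below $\ell$, and let $Z$ be the measure of its $\ell$-stray flips. Then $X+Z\le2^{-\ell}D$. By (6), the flow of the group has norm at most $4D\,2^{-\ell}+Z$. Removing the low-rank pairs changes this norm by at most $X$. So the group costs at most
$$4D\,2^{-\ell}+Z+2X\le6D\,2^{-\ell}.$$
If $\ell(I)=0$, the group costs at most $|A|\le4D$.

Each value $\ell(I)<K$ occurs for $O(1)$ intervals. At most $n$ nonempty groups have $\ell(I)=K$, and $2^K>4n$. So the total cost is $O(D)$.

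**Recourse.** Once $I\subseteq[0,C_t)$, no later step joins its group. So the group's matching stays fixed while $I$ remains maximal. The interval of a request only grows with time.

A request of rank $g$ can differ from its base assignment only when $\ell(I)\le g$. This allows $O(g+1)$ possible lengths of $I$, so the request is reassigned $O(g+1)$ times. By Lemma 12(d), the ranks sum to at most $16n$. So there are $O(n)$ reassignments. ∎

### 7.3 Approaching the optimum

**Proposition 13.** Suppose we are given only $D>0$ with $\mathrm{OPT}\le D$. Let $1/\delta\ge4$ be an integer. Then a deterministic algorithm maintains cost at most $\mathrm{OPT}_t+O(\delta D)$, with $O(\delta^{-5}t)$ reassignments by time $t$.

*Proof.* First suppose that a bound $n$ on the number of requests is known. The algorithm restarts at certain times $s$, beginning with $s=0$.

At a restart, split $[\frac12-\delta,\frac12+\delta]$ into $1/\delta$ closed intervals of length $2\delta^2$. One of them, $Y$, has $|A(\{s\},Y)|\le4\delta D$. Let $\theta$ be its midpoint. Match the first $s$ requests optimally to the servers used by $\mathrm{Tilt}_\theta$. By Lemma 4(c), this costs
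$$\|F_s^\theta\|_1\le\frac{1+2\delta}{1-2\delta}\,\mathrm{OPT}_s\le\mathrm{OPT}_s+8\delta D.$$

Serve later requests from the remaining servers using Proposition 11, with budget $5\delta D$. Its promise holds as long as $\|F_t^\theta-F_s^\theta\|_1\le5\delta D$, because this norm bounds the optimum of the residual instance. Restart at the first $t$ for which the inequality fails.

At that time, a set of cells of measure more than $\delta D$ lies outside $A(\{s\},Y)$ and has changed state at tilt $\theta$. Each of these cells has made a $\delta^2$-jump over $[s,t]$. By Lemma 9, there are $O(\delta^{-5})$ restarts. Each restart, with the run that follows it, makes $O(n)$ reassignments.

If $n$ is unknown, use the guesses $1,2,4,\dots$. When a guess is exceeded, simulate the next one from the beginning and adopt its matching. The resulting bounds form a geometric sum. ∎

### 7.4 Removing the bound on the optimum

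Let $1/\gamma\ge2$ be an integer. Step $t$ belongs to *phase* $p\in\mathbb Z$ if $\gamma^{1-p}<\mathrm{OPT}_t\le\gamma^{-p}$, and to phase $-\infty$ if $\mathrm{OPT}_t=0$. Phases are nondecreasing in time. Lemma 4(c) gives $\|F_t^{1/2}\|_1\le\mathrm{OPT}_t$.

In phase $-\infty$, follow $\mathrm{Tilt}_{1/2}$, at zero cost. In phase $p$, treat old and recent requests separately.

*Old requests.* For each phase $q\le p-2$, match its requests optimally to the servers that $\mathrm{Tilt}_{1/2}$ gave them, and never change these pairs again. The flow of phase $q$ is a difference of two flows of norm at most $\gamma^{-q}$. So the old requests cost at most $4\gamma^{2-p}\le4\gamma\,\mathrm{OPT}_t$ in total.

*Recent requests.* The requests of phases $p-1$ and $p$, with the remaining servers, form an instance of their own. Let $t_0$ be the number of old requests. The optimum of this instance is at most
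$$\|F_t^{1/2}-F_{t_0}^{1/2}\|_1\le(1+\gamma)\,\mathrm{OPT}_t\le D:=2\gamma^{-p}.$$
Run Proposition 13 on it with $\delta=\gamma^2$, feeding in the requests of phase $p-1$ first.

Since $\delta D\le2\gamma\,\mathrm{OPT}_t$, the total cost is $(1+O(\gamma))\,\mathrm{OPT}_t$. Each request takes part in at most two runs of Proposition 13 and is frozen at most once. So there are $O(\gamma^{-10}t)$ reassignments by time $t$. Choosing $\gamma=\Theta(\varepsilon)$ small enough proves Theorem 3. ∎

## 8. What remains open

The deterministic ratio without recourse now lies between $\Omega(\sqrt{\log n})$ and $O(\log^{2/3}n)$. We have not closed this gap. The recourse bound of Theorem 3 is amortized, and we do not know whether a constant number of reassignments at each arrival suffices.

## References

1. A. Antoniadis, C. Fischer, A. Tönnis. A collection of lower bounds for online matching on the line. LATIN 2018.
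2. J. L. Bentley, J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms* 1, 1980.
3. E. Bishop. An upcrossing inequality with applications. *Michigan Math. J.* 13, 1966.
4. J. R. Dorronsoro. A characterization of potential spaces. *Proc. Amer. Math. Soc.* 95, 1985.
5. A. Gupta, K. Lewi. The online metric matching problem for doubling metrics. ICALP 2012.
6. V. Gupta, R. Krishnaswamy, S. Sandeep. Permutation strikes back: The power of recourse in online metric matching. APPROX 2020; arXiv:1911.12778.
7. T. Harada. A constant-competitive algorithm for online metric matching on the line with $o(\log n)$ amortized recourse. arXiv:2612.15455, 2026.
8. P. W. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.* 102, 1990.
9. B. Kalyanasundaram, K. Pruhs. Online weighted matching. *J. Algorithms* 14, 1993.
10. S. Khuller, S. G. Mitchell, V. V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. *Theor. Comput. Sci.* 127, 1994.
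11. N. Megow, L. Nölke. Online minimum cost matching on the line with recourse. arXiv:2001.03107; APPROX 2020.
12. E. Peserico, M. Scquizzato. Matching on the line admits no $o(\sqrt{\log n})$-competitive algorithm. *ACM Trans. Algorithms* 19(3), 2023.
13. S. Raghvendra. Optimal analysis of an online algorithm for the bipartite matching problem on a line. SoCG 2018.
14. K. Wang. An $\Omega(\log n)$ lower bound for online matching on the line. arXiv:2105.12086, 2021.
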